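\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\pf}{\noindent{\bf Proof.}\ }
\def\qed{\hfill ~\vrule height6pt width6pt depth0pt\medskip}
\newcommand{\g}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tR}{\mathfrak t_{\mathbb R}}
\newcommand{\sfPhi}{\mathsf{\Phi}}
\newcommand{\I}{\mathrm i}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\bT}{\mathbf T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bk}{\mathbf k}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}

\begin{document}
\title{\small\bf STOKES PHENOMENON AT A THIRD ORDER POLE,\\ PBW BASES AND THE TETRAHEDRON EQUATION}
\author{Claude}
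\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Stokes phenomenon at a pole of order two is known to produce Drinfeld twists and solutions of the Yang-Baxter equation. In this paper, we prove a theorem of Kohno-Drinfeld type at a pole of order three, for every simple Lie algebra $\g$ and every $0<q<1$. We identify the solutions of the quantum isomonodromy equation with the positive part of $U_q(\g)$. The canonical solutions become Lusztig's PBW bases, and a unipotent Stokes matrix becomes the bar involution. For $\fsl_3$, the transition between the two real asymptotic zones is the Kapranov-Voevodsky solution of Zamolodchikov's tetrahedron equation. These results follow from a computation of the quantum Stokes matrix at the pole: it is Soibelman's representation of the quantized function algebra attached to the longest Weyl group element.
\end{abstract}

\setcounter{tocdepth}{1}
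\tableofcontents

\section{Introduction and main results}

By the theorem of Kohno \cite{Ko1} and Drinfeld \cite{Dr}, the $R$-matrix of a quantum group describes the monodromy of the Knizhnik-Zamolodchikov equation. More of the quantum group becomes visible when the equation has a pole of order two. Boalch \cite{Bo} found the dual Poisson Lie group in the Stokes matrices at such a pole. Xu \cite{Xu1} showed that the connection matrix solves the gauge equation for the Alekseev-Meinrenken dynamical $r$-matrix, and is the semiclassical limit of a Drinfeld twist. The twist itself, the $R$-matrix and the representations of the quantum group were obtained from Stokes data in \cite{TL2,TLX,Xu2,Xu3}.

Quantum groups also give rise to three dimensional integrability. Each reduced word for the longest Weyl group element defines a PBW basis of $U_q^+(\g)$ \cite{Lu1} and an irreducible representation of the quantized function algebra \cite{So}. Kapranov and Voevodsky \cite{KV} observed that, for $\fsl_3$, the intertwiner between the two such representations solves Zamolodchikov's tetrahedron equation \cite{Za}
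\begin{equation}\label{TE}
R_{356}R_{246}R_{145}R_{123}=R_{123}R_{145}R_{246}R_{356}.
\end{equation}
By \cite{Se,KOY}, the intertwiners are the transition matrices between the PBW bases. On the geometric side, Manin and Schechtman \cite{MS} introduced hyperplane arrangements which are to \eqref{TE} what the braid arrangement is to the Yang-Baxter equation, and Kohno \cite{Ko2} studied integrable connections on their complements.

Our aim is to obtain these intertwiners as Stokes matrices of an explicit flat connection. The connection comes from a pole of order three. All the results hold at numerical values of $q$.

\subsection*{The quantum isomonodromy equation}
Let $\g$ be a complex simple Lie algebra of rank at least two, $\tR$ the real span of its coroots, and $\sfPhi_+$ the set of positive roots. Let $e_\alpha$ be root vectors, with $[e_\alpha,e_\beta]=\nu_{\alpha\beta}e_{\alpha+\beta}$, normalized as in Section \ref{s21}. We fix
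\[\hbar>0,\qquad q=e^{-\pi\hbar},\qquad b\in\tR\ \text{ with }\alpha(b)>0\text{ for all }\alpha\in\sfPhi_+.\]
Let $\cF$ be the Fock space of ordinary (undeformed) oscillators $a_\alpha,a_\alpha^*$, $\alpha\in\sfPhi_+$. It has number operators $N_\alpha=a_\alpha^*a_\alpha$ and an orthonormal basis $|m\rangle$, $m\in\mathbb N^{\sfPhi_+}$. For a finite dimensional unitary $\g$-module $V$ and $c\in\tR$, we consider the equation on $V\otimes\cF$
\begin{equation}\label{Lax}
\I\frac{dF}{dz}=(zb+c+Y)F,\qquad Y=\sum_{\alpha\in\sfPhi_+}\sqrt{\hbar\,\alpha(b)}\,(e_\alpha a_\alpha+e_{-\alpha}a_\alpha^*).
\end{equation}
Its only singularity is a pole of order three at infinity.

Set $\sigma_\alpha=\alpha/\alpha(b)$, a linear form on $\tR$. For a pair $p=\{\alpha,\beta\}$ of positive roots whose sum is a root, set
\[X_p=\nu_{\alpha\beta}\,a^*_{\alpha+\beta}a_\alpha a_\beta,\qquad
\ell_p=\Big(\frac{\alpha(b)\beta(b)}{\alpha(b)+\beta(b)}\Big)^{1/2}(\sigma_\alpha-\sigma_\beta).\]
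The product $\ell_pX_p$ does not depend on the order of the pair. The isomonodromic deformation of \eqref{Lax} in $c$ is governed by the following flat connection on $\cF$:
\begin{equation}\label{iso}
\I\,\partial_u\Psi=H_u(c)\Psi,\qquad
H_u(c)=-\sum_{\alpha\in\sfPhi_+}\frac{\alpha(u)\alpha(c)}{\alpha(b)}N_\alpha+\sqrt\hbar\sum_p\ell_p(u)(X_p+X_p^*),\qquad u\in\tR.
\end{equation}
Both equations are direct sums of finite dimensional systems.

\subsection*{Stokes matrices and PBW bases}
A {\em chamber} is a connected component $C$ of the set of $c\in\tR$ for which the numbers $\sigma_\alpha(c)$, $\alpha\in\sfPhi_+$, are distinct. Each chamber determines a canonical solution $\Psi_C$ of \eqref{iso}, with explicit diagonal asymptotics at infinity in $C$ (Proposition \ref{canPsi}). It also orders the positive roots, and thereby determines a reduced word and a normalized PBW basis $\widehat E_C(m)$ of $U_q^+(\g)$ (Section \ref{s32}). Our main result is

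\begin{thm}\label{main}
There is a linear isomorphism $\mathcal I$ from $U_q^+(\g)$ onto the space of $\cF$-valued solutions of \eqref{iso} such that
\[\mathcal I\big(\widehat E_C(m)\big)=\Psi_C|m\rangle\]
for every chamber $C$ and every $m$. Thus the Stokes matrix $\Psi_{C'}^{-1}\Psi_C$ is the transition matrix between the PBW bases of $C$ and $C'$.
\end{thm}

On a complex line $\{tc\}$ with $c\in C$, there is also a canonical solution $\Psi_c^{\rm im}$ in the direction $\arg t=\pi/2$. It differs from $\Psi_C$ by a unipotent Stokes matrix. That matrix is the bar involution, from which Lusztig's canonical basis is constructed:

\begin{thm}\label{bar}
The isomorphism $\mathcal I$ takes the bar conjugates of the PBW monomials of $C$, with the same normalizing factors, to the solutions $\Psi_c^{\rm im}|m\rangle$.
\end{thm}

\subsection*{The tetrahedron equation}
For $\g=\fsl_3$, equation \eqref{iso} reduces to the three-wave equation
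\begin{equation}\label{3wave}
\I\frac{d\Psi}{dt}=\big(-tN_3+\sqrt\hbar\,(a_1a_2^*a_3+a_1^*a_2a_3^*)\big)\Psi.
\end{equation}
For $\g=\fsl_n$, the hyperplanes $\ell_p=0$ are those on which three of the lines $z\mapsto b_iz+c_i$ are concurrent. They form the Manin-Schechtman arrangement.

\begin{cor}\label{tetra}
The scattering matrix of \eqref{3wave} from $t=-\infty$ to $t=+\infty$ is the Kapranov-Voevodsky operator $R$, up to the diagonal phases in \eqref{WR}. For $\fsl_n$, the Stokes matrix across each Manin-Schechtman hyperplane is $R$, acting on the three corresponding oscillators. For $\fsl_4$, equation \eqref{TE} says that the two ways of passing from a chamber to its opposite give the same result.
\end{cor}

\subsection*{Quantum Stokes matrices and quantized function algebras}
Let $S_V(c)$ be the transition matrix between the canonical solutions of \eqref{Lax} at the two ends of the real axis. We deduce the above results from

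\begin{thm}\label{soib}
Every finite dimensional unitary $\g$-module $V$ carries a unitary $U_q(\g)$-module structure with the same weight spaces, and a unitary operator $P_V$, such that for every chamber $C$ and every $c\in\tR$
\[\Psi_C(c)^{-1}S_V(c)\Psi_C(c)=\bT_C\,P_V.\]
Here $\bT_C$ is the matrix of coefficients of this $U_q(\g)$-module, evaluated in Soibelman's representation for the reduced word of $C$.
\end{thm}

The closest earlier results are in two papers of Xu, both for $\mathfrak{gl}_n$. In \cite{Xu4}, he proves exchange relations for the quantum Stokes matrices at a pole of any order, with formal $\hbar$. He asks there for the quantum isomonodromy system and for a relation with canonical and crystal bases. Our theorems give both for the equation \eqref{Lax}. In \cite{Xu5}, he factorizes the classical Stokes matrices at a third order pole, allowing also a simple pole at the origin. Proposition \ref{factor} below is a quantum counterpart of that factorization.

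We use several other known ideas. Equation \eqref{iso} quantizes an isomonodromy system of the kind introduced in \cite{JMU}; see \cite{NS,Re} for such quantizations in type $A$. The use of flatness to separate level crossings is the method of \cite{SYCPS}. Transition probabilities for the driven Tavis-Cummings model, of which \eqref{3wave} is a case, were found in \cite{SL,SS}. Bazhanov and Sergeev \cite{BS} derived $R$ from a local Yang-Baxter equation for $q$-oscillators, with an ansatz motivated by three-wave scattering. Finally, the monodromy of the Casimir connection, which appears in our proof, was related to quantum groups by Toledano Laredo \cite{TL1}.

\vspace{3mm}
The paper is arranged as follows. Section 2 constructs the canonical solutions and proves isomonodromy. Section 3 collects the facts about quantum groups that we need. Section 4 factorizes $S_V$. Section 5 proves the results stated above. The Appendix derives the asymptotics of \eqref{iso}.

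\section{Canonical solutions and quantum isomonodromy}
In Section \ref{s21}, we show that \eqref{Lax} and \eqref{iso} are compatible. Section \ref{s22} gives the estimate used for all our asymptotics. In Section \ref{s23}, we define the canonical solutions and the Stokes matrices.

\subsection{Flatness}\label{s21}
We normalize the invariant form so that short roots have square length $2$. We choose the root vectors so that $(e_\alpha,e_{-\alpha})=1$ and $\nu_{\alpha\beta}=-\nu_{-\alpha,-\beta}\in\mathbb R$. Then $\nu_{\alpha\beta}=\nu_{\beta\gamma}=\nu_{\gamma\alpha}$ whenever $\alpha+\beta+\gamma=0$. A module is unitary if $e_\alpha^*=e_{-\alpha}$. For $\alpha\in\sfPhi_+$, put
\[h_\alpha=[e_\alpha,e_{-\alpha}],\quad \kappa_\alpha=\tfrac12(e_\alpha e_{-\alpha}+e_{-\alpha}e_\alpha),\quad
\eta_\alpha=\tfrac12\hbar(\alpha,\alpha),\quad q_\alpha=e^{-\pi\eta_\alpha},\quad n_\alpha=N_\alpha+\tfrac12.\]
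We denote by $\fsl_2^\alpha$ the subalgebra with standard generators $\sqrt{2/(\alpha,\alpha)}\,e_{\pm\alpha}$. For a simple root $\alpha_i$ we write $q_i$, $\kappa_i$, $\fsl_2^i$.

The space $\cF$ is the algebraic span of the vectors $|m\rangle$, and $|m\rangle$ has weight $\sum m_\alpha\alpha$. Our equations preserve the total weight. {\em All limits and estimates are taken on a fixed total weight space, which is finite dimensional.} Elements of $\g$ act on $V\otimes\cF$ through $V$ only.

For $\alpha\in\sfPhi_+$, let $y_\alpha=\sqrt{\hbar\alpha(b)}\,a_\alpha$ and $y_{-\alpha}=y_\alpha^*$. Then $[y_\alpha,y_{-\alpha}]=\hbar\alpha(b)$ for every root $\alpha\in\sfPhi$. Set $Y_u=\sum_{\alpha\in\sfPhi}\sigma_\alpha(u)e_\alpha y_\alpha$, so that $Y=Y_b$.

\begin{pro}\label{flat}
The operators $L=zb+c+Y$ and $M_u=zu+Y_u+H_u(c)$, $u\in\tR$, commute. So do the operators $H_u(c)$. Consequently, \eqref{iso} and the system $\I\partial_zF=LF$, $\I\partial_uF=M_uF$ are flat.
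\end{pro}
\pf The cubic part of $H_u$ can be written as
\[\frac1\hbar\sum_{\{\alpha,\beta,\gamma\}}\nu_{\alpha\beta}\frac{\alpha(b)\beta(u)-\alpha(u)\beta(b)}{\alpha(b)\beta(b)\gamma(b)}\,y_\alpha y_\beta y_\gamma.\]
The sum is over the triples of roots with sum zero, and each term is symmetric in $\alpha,\beta,\gamma$. Hence, for every root $\gamma$,
\[[y_\gamma,H_u]=-\gamma(c)\sigma_\gamma(u)y_\gamma-\sum_{\{\alpha,\beta\}:\,\alpha+\beta=\gamma}\nu_{\alpha\beta}\big(\sigma_\beta(u)-\sigma_\alpha(u)\big)y_\alpha y_\beta.\]
In $[Y_u,Y_v]$ the terms with opposite roots cancel, because $\sigma_{-\alpha}=\sigma_\alpha$. The last formula therefore says that $[Y,H_u]=-[c,Y_u]-[Y,Y_u]$. Together with $[u,Y_v]=[v,Y_u]$, this gives $[L,M_u]=0$.

For the same reasons, $[M_u,M_v]$ is independent of $z$ and has the form $\sum_\gamma e_\gamma\otimes O_\gamma+[H_u,H_v]$. It commutes with $L$ for all $z$, hence with $b$, so the sum over $\gamma$ vanishes. Taking $V$ faithful, we see that $[H_u,H_v]$ commutes with every $y_\gamma$. It kills $|0\rangle$, so it is zero. Finally, $\partial_uL=\partial_zM_u$ and $\partial_uH_v=\partial_vH_u$.
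\qed

\subsection{A comparison lemma}\label{s22}
A one-form $\omega$ with values in Hermitian matrices defines a unitary parallel transport by $\I\,dF=\omega F$. By Duhamel's formula, the transports of $\omega$ and $\omega'$ along a path differ by at most $\int\|\omega-\omega'\|$.

\begin{lem}\label{compare}
Let $D,B,B',A_0$ be Hermitian one-forms, $G_1,G_2$ anti-Hermitian functions, and $\delta\geq1$ a function. Assume that $[D,G_1]=-B$, $B=O(1)$ and $G_1=O(\delta^{-1})$.
\begin{itemize}
\item[(a)] Suppose that $\frac12[B,G_1]+[D,G_2]=A_0$, that $A_0=O(\delta^{-1})$, and that $G_2,dG_1,dG_2$ are $O(\delta^{-2})$. Then the transports of $D+B$ and $D+A_0$ along a path from $x$ to $x'$ differ by
\[O\Big(\delta(x)^{-1}+\delta(x')^{-1}+\int\delta^{-2}\,ds\Big).\]
\item[(b)] Suppose that $\delta$ is constant, $B'=O(1)$ and $dG_1=O(\delta^{-1})$. Then the transports of $D+B+B'$ and $D+B'$ along a path of length $s$ differ by $O((1+s)/\delta)$.
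\end{itemize}
The constants depend only on those in the hypotheses. No bound on $D$ is needed.
\end{lem}
\pf (a) Put $G=G_1+G_2$. Then $[D,G]=-B+A_0-\frac12[B,G_1]$ is bounded. Expanding in iterated commutators, we get
\[e^{-G}De^G=D-B+A_0-[B,G_1]+O(\delta^{-2}),\qquad e^{-G}Be^G=B+[B,G_1]+O(\delta^{-2}).\]
Also $e^{-G}de^G=O(\delta^{-2})$. So the unitary gauge transformation $e^G=1+O(\delta^{-1})$ takes $D+B$ to $D+A_0+O(\delta^{-2})$. Now apply Duhamel's formula.

(b) In the same way, $e^{G_1}$ takes $D+B+B'$ to $D+B'+O(\delta^{-1})$.
\qed

\subsection{Canonical solutions and Stokes matrices}\label{s23}
{\bf Chambers and reduced words.} Let $C$ be a chamber and $c\in C$. Number the positive roots $\beta_1,\dots,\beta_r$ so that $\sigma_{\beta_1}(c)<\dots<\sigma_{\beta_r}(c)$. As $z$ decreases from $+\infty$ to $-\infty$, the point $zb+c$ starts in the dominant Weyl chamber and crosses the hyperplanes $\beta_1=0,\dots,\beta_r=0$ in this order. So there is a reduced word $w_0=s_{i_1}\cdots s_{i_r}$ for the longest element, with $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$.

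For standard generators $e,f$ of $\fsl_2$, let $\dot s=\exp(-e)\exp(f)\exp(-e)$. The corresponding elements $\dot s_i$ of the simply connected group satisfy the braid relations. Put $g_k=\dot s_{i_1}\cdots\dot s_{i_k}$, so that $g_r$ is independent of $C$. Define signs $\epsilon_k$ and a diagonal operator $\epsilon_C$ by
\[{\rm Ad}(g_{k-1})e_{\alpha_{i_k}}=\epsilon_ke_{\beta_k},\qquad \epsilon_C=\prod_k\epsilon_k^{N_{\beta_k}}.\]

\noindent{\bf The isomonodromy equation.} For $\eta>0$ and $n\in\mathbb N$, let
\[\chi_\eta(n)=\prod_{k=1}^n\exp\big(\I\arg\Gamma(1+\I\eta k)-\I\pi/4\big).\]
We introduce the diagonal operators
\[Q_\alpha(c)=-\tfrac12\alpha(b)\sigma_\alpha(c)^2N_\alpha,\qquad Q=\sum_\alpha Q_\alpha,\qquad
\Delta_\alpha=\chi_{\eta_\alpha}(N_\alpha)\,\alpha(b)^{-\I\eta_\alpha N_\alpha(N_\alpha+1)/2},\]
\begin{equation}\label{Xi}
\Xi(c)=e^{-\I Q(c)}\prod_{\{\alpha,\beta\}}|\sigma_\alpha(c)-\sigma_\beta(c)|^{-\I\hbar(\alpha,\beta)(n_\alpha n_\beta-\frac14)}\prod_\alpha\Delta_\alpha^{-1}.
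\end{equation}
The first product is over unordered pairs of distinct positive roots. Note that $\Xi(c)$ is unitary.

\begin{pro}\label{canPsi}
For each chamber $C$, there is a unique fundamental solution $\Psi_C$ of \eqref{iso} such that $\Xi(\tau c)^{-1}\Psi_C(\tau c)\to\epsilon_C$ as $\tau\to+\infty$, for every $c\in C$. It is unitary.
\end{pro}
\pf This is proved in the Appendix.\qed

\noindent{\bf The equation in $z$.} Write $x=zb+c$, and let $z_\alpha=-\sigma_\alpha(c)$ be the value of $z$ at which $\alpha(x)=0$. We apply Lemma \ref{compare}(a) with
\[D=x\,dz,\qquad B=Y\,dz,\qquad G_1=-\sum_{\alpha\in\sfPhi}\frac{e_\alpha y_\alpha}{\alpha(x)},\qquad \delta=\min_\alpha|z-z_\alpha|.\]
Since $[e_\alpha a_\alpha,e_{-\alpha}a_\alpha^*]=h_\alpha n_\alpha+\kappa_\alpha$, we have
\[\tfrac12[Y,G_1]=\hbar\sum_{\alpha\in\sfPhi_+}\frac{h_\alpha n_\alpha+\kappa_\alpha}{z-z_\alpha}+\sum_{\gamma\in\sfPhi}e_\gamma\otimes O_\gamma(z),\]
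where $O_\gamma$ is $O(\delta^{-1})$ and its derivative is $O(\delta^{-2})$. The second sum is removed by $G_2=-\sum e_\gamma\otimes O_\gamma/\gamma(x)$. So the lemma compares \eqref{Lax}, {\em uniformly in $c$}, with
\begin{equation}\label{outer}
\I\frac{dF}{dz}=\Big(x+\hbar\sum_{\alpha\in\sfPhi_+}\frac{h_\alpha n_\alpha+\kappa_\alpha}{z-z_\alpha}\Big)F.
\end{equation}
Put
\[\Lambda=\hbar\sum_{\alpha\in\sfPhi_+}(h_\alpha n_\alpha+\kappa_\alpha),\qquad \varphi(z)=\tfrac12z^2b+zc,\qquad \Omega_c(z)=e^{-\I\varphi(z)}|z|^{-\I\Lambda}.\]
For fixed $c$, the coefficient of \eqref{outer} is $x+\Lambda/z+O(z^{-2})$, and $\Lambda$ commutes with $\tR$. Hence \eqref{Lax} has unique unitary solutions $F_\pm$ with $\Omega_c(z)^{-1}F_\pm(z)\to1$ as $z\to\pm\infty$.

\begin{defi}
The quantum Stokes matrix of \eqref{Lax} is $S_V(c)=F_+^{-1}F_-$. The Stokes matrices of \eqref{iso} are the operators $\Psi_{C'}^{-1}\Psi_C$.
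\end{defi}
These operators compare real directions and are unitary. Their unipotent factors are discussed in Section \ref{s53}.

\begin{pro}\label{isomono}
For any unitary solution $\Psi$ of \eqref{iso}, the operator $\Psi(c)^{-1}S_V(c)\Psi(c)$ is independent of $c$.
\end{pro}
\pf Fix $c,c'$ and put $U=\Psi(c')\Psi(c)^{-1}$. Consider the transport of $\I\partial_uF=M_uF$ from $c$ to $c'$ at a fixed large value of $|z|$. We apply Lemma \ref{compare}(b), with $D,B,B'$ given by the three terms of $M_u$ and with $G_1=-\sum e_\alpha y_\alpha/(z\alpha(b))$. The transport is
\[e^{-\I z(c'-c)}U+O(1/z)=\Omega_{c'}(z)\,U\,\Omega_c(z)^{-1}+O(1/z).\]
Here $U$ commutes with $\Lambda$ because it preserves the weights of $\cF$. By Proposition \ref{flat}, the transport around the rectangle with vertices $(\pm z,c)$, $(\pm z,c')$ is trivial. Letting $z\to\infty$ gives $S_V(c')U=US_V(c)$.
\qed

\section{Quantized function algebras and PBW bases}
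In Section \ref{s31}, we describe Soibelman's representation in rank one. In Section \ref{s32}, we state the theorems of Soibelman and of Kuniba-Okado-Yamada.

\subsection{Rank one}\label{s31}
Here $q\in(0,1)$ is arbitrary. Write $[n]=(q^n-q^{-n})/(q-q^{-1})$ and $(q^2)_n=\prod_{k=1}^n(1-q^{2k})$. Let $V_d$ be the space with orthonormal basis $v_{l,m}$, $l+m=d$. It is an irreducible unitary module over both $\fsl_2$ and $U_q(\fsl_2)$, by
\[ev_{l,m}=\sqrt{(l+1)m}\;v_{l+1,m-1},\qquad Ev_{l,m}=\sqrt{[l+1][m]}\;v_{l+1,m-1},\qquad Kv_{l,m}=q^{l-m}v_{l,m}.\]
The lowering operators are $f=e^*$ and $E^*$. We have $\dot s^{-1}v_{l,m}=(-1)^lv_{m,l}$. An operator given on each $V_d$ extends uniquely to all unitary modules so as to commute with module maps. We always use this extension.

On $\ell^2(\mathbb N)$, let $\ba|n\rangle=\sqrt{1-q^{2n}}\,|n-1\rangle$ and $\bk|n\rangle=q^n|n\rangle$. Soibelman's representation of the quantized function algebra of $SU(2)$ sends the matrix of coefficients of $V_1$ to
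\[\cT=\begin{pmatrix}\ba&-q\bk\\ \bk&\ba^*\end{pmatrix}.\]
We also write $\cT$ for the image of the matrix of coefficients of $V_d$. It is a unitary operator on $V_d\otimes\ell^2(\mathbb N)$, given by the usual coaction on the quantum plane $\sx\sy=q\sy\sx$. Namely, with $v_{l,m}=((q^2)_l(q^2)_m)^{-1/2}\,\sy^m\sx^l$,
\begin{equation}\label{plane}
\cT(\sy^m\sx^l\otimes\xi)=(-q\sx\otimes\bk+\sy\otimes\ba^*)^m(\sx\otimes\ba+\sy\otimes\bk)^l(1\otimes\xi).
\end{equation}

\begin{lem}\label{entries}
Put $\cT_{jk}=\langle j|\cT|k\rangle\in{\rm End}(V_d)$. Then $\cT_{00}$ is invertible, and
\[\cT_{01}\cT_{00}^{-1}=q^{-1/2}\sqrt{1-q^2}\,EK^{-1/2},\qquad \cT_{10}\cT_{00}^{-1}=-q^{-3/2}\sqrt{1-q^2}\,E^*K^{1/2}.\]
\end{lem}
\pf By \eqref{plane}, the operators $\cT_{00}$, $\cT_{01}$, $\cT_{10}$ send $\sy^l\sx^m$ respectively to
\[(-q)^l\sx^l\sy^m,\qquad \sqrt{1-q^2}\,[m](-q)^l\sx^{l+1}\sy^{m-1},\qquad \sqrt{1-q^2}\,[l](-q)^{l-1}\sx^{l-1}\sy^{m+1}.\]
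Now use $\sx^l\sy^m=q^{lm}((q^2)_l(q^2)_m)^{1/2}v_{l,m}$.
\qed

\subsection{Intertwiners and transition matrices}\label{s32}
A unitary $U_q(\g)$-module is a finite dimensional Hilbert space, orthogonally graded by the weight lattice, with operators $E_i$ of weight $\alpha_i$ satisfying the quantum Serre relations and
\begin{equation}\label{Uq}
[E_i,E_j^*]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}}.
\end{equation}
Here $K_i$ acts on the weight $\mu$ by $q^{(\alpha_i,\mu)}$. The coproduct of $E_i$ is $E_i\otimes K_i^{-1/2}+K_i^{1/2}\otimes E_i$.

Let $\bT_i$ be the operator $\cT$ for the $i$-th copy of $U_{q_i}(\fsl_2)$. We write $\bT_i^{(\beta)}$ when $\ell^2(\mathbb N)$ is the space of the oscillator $\beta$. Soibelman's representation for the reduced word of $C$ acts on the Hilbert completion of $\cF$. It sends the matrix of coefficients of a module to
\begin{equation}\label{TC}
\bT_C=\bT_{i_1}^{(\beta_1)}\cdots\bT_{i_r}^{(\beta_r)}.
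\end{equation}

\begin{thm}[\cite{So}]\label{Soibelman}
These representations are irreducible. For any $C,C'$, there is a unique unitary operator $R_{C'C}$ which fixes $|0\rangle$ and satisfies $R_{C'C}\bT_C=\bT_{C'}R_{C'C}$ for all modules.
\end{thm}

Let $T_i$ be Lusztig's automorphisms of $U_q(\g)$, in the convention of \cite{KOY}: for $j\ne i$,
\[T_i(E_j)=\sum_k(-q_i)^kE_i^{(k)}E_jE_i^{(-a_{ij}-k)},\]
where $(a_{ij})$ is the Cartan matrix and $E_i^{(k)}$ a divided power. The root vectors of $C$ are $E_{\beta_k}=T_{i_1}\cdots T_{i_{k-1}}(E_{i_k})$. The PBW basis and its normalization are
\[E_C(m)=E_{\beta_1}^{(m_{\beta_1})}\cdots E_{\beta_r}^{(m_{\beta_r})},\qquad
\widehat E_C(m)=\varrho(m)E_C(m),\qquad \varrho(m)=\prod_\alpha(q_\alpha^2)_{m_\alpha}^{1/2}.\]

\begin{thm}[\cite{KOY}]\label{KOY}
We have $\widehat E_C(m)=\sum_{m'}\langle m'|R_{C'C}|m\rangle\,\widehat E_{C'}(m')$.
\end{thm}
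In \cite{KOY}, this is written in the basis $\varrho(m)|m\rangle$ of $\cF$. Our matrix $\cT$ has the parameters $\mu=1$, $\alpha=-q$ of that paper. Changing the parameters $\alpha$ conjugates all the $\bT_i$ by one element of the torus, and so does not change the intertwiners.

\section{Factorization of the quantum Stokes matrix}
For large $c$, equation \eqref{Lax} is close to an equation of rank one near each point $z_\alpha$, and is governed by the Casimir connection between these points. We study the two pieces in Sections \ref{s41} and \ref{s42}, and combine them in Section \ref{s43}. The rank one formula is first proved for $V_0$ and $V_1$. In Section \ref{s44}, we deduce it for all $V_d$ from the case $\g=\fsl_3$.

\subsection{The equation of rank one}\label{s41}
Let $\eta>0$. On the tensor product of a unitary $\fsl_2$-module with one oscillator, consider
\begin{equation}\label{rank1}
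\I\frac{dF}{dt}=\big(-tN+\sqrt\eta\,(ea+fa^*)\big)F.
\end{equation}
Lemma \ref{compare}(a), with $G_1=\sqrt\eta\,(fa^*-ea)/t$ and $G_2=0$, gives unique solutions
\[F_\pm(t)=e^{\I t^2N/2}|t|^{-\I\eta[ea,fa^*]}+o(1),\qquad t\to\pm\infty.\]
Let $W=F_+^{-1}F_-$ be the scattering matrix. Define $Jv_{l,m}=\chi_\eta(l)\chi_\eta(m)v_{l,m}$, and note that $J$ commutes with $\dot s$.

\begin{pro}\label{W}
On $V_d$, with $\cT$ taken at the parameter $e^{-\pi\eta}$, we have
\[W=\chi_\eta(N)^{-1}J^{-1}\,\cT\dot s^{-1}\,J\chi_\eta(N).\]
\end{pro}
\noindent{\bf Proof for $d\leq1$.} The case $d=0$ is trivial. Let $d=1$, so that $J$ is a scalar. The vector $v_{0,1}\otimes|0\rangle$ is fixed by $W$. On the span of $v_{1,0}\otimes|n-1\rangle$ and $v_{0,1}\otimes|n\rangle$, after removing a scalar, we have the Landau-Zener system \cite{Ze}
\[\I\psi_1'=t\psi_1+\sqrt\lambda\,\psi_2,\qquad \I\psi_2'=\sqrt\lambda\,\psi_1,\qquad\lambda=\eta n.\]
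One solution is given by the parabolic cylinder function $\psi_2=\int_0^\infty e^{\I p^2/2-\I tp}p^{-\I\lambda-1}dp$, defined by analytic continuation in $\lambda$. Its classical asymptotics are
\[\psi_2=\Gamma(-\I\lambda)e^{\mp\pi\lambda/2}|t|^{\I\lambda}+o(1)\quad(t\to\pm\infty),\qquad
\psi_1=\sqrt{2\pi/\lambda}\,e^{\I\pi/4-\I t^2/2}t^{-\I\lambda}+o(1)\quad(t\to+\infty),\]
and $\psi_1\to0$ as $t\to-\infty$. They give the second column of this block of $W$. The block lies in $SU(2)$, so it equals
\[\begin{pmatrix}e^{-\pi\lambda}&\theta\sqrt{1-e^{-2\pi\lambda}}\\-\bar\theta\sqrt{1-e^{-2\pi\lambda}}&e^{-\pi\lambda}\end{pmatrix},\qquad\theta=\frac{\chi_\eta(n)}{\chi_\eta(n-1)}.\]
Therefore $\chi_\eta(N)W\chi_\eta(N)^{-1}=\begin{pmatrix}e^{-\pi\eta}\bk&\ba\\-\ba^*&\bk\end{pmatrix}=\cT\dot s^{-1}$.
\qed

We write $\cT_\alpha$ and $J_\alpha$ for the operators $\cT$ and $J$ of the $\fsl_2^\alpha$-module $V$, with $\eta=\eta_\alpha$.

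\subsection{The Casimir connection}\label{s42}
The Casimir connection
\[\I\,d\Theta=\hbar\sum_{\alpha\in\sfPhi_+}\kappa_\alpha\frac{d\alpha}{\alpha}\,\Theta\]
on $V$ is flat and Weyl group equivariant \cite{FMTV,MTL}, and it preserves the weights. Let $\Theta$ be its unitary solution on the dominant Weyl chamber with $\Theta(b)=1$. We extend $\Theta$ to the other Weyl chambers by $\Theta(wx)=\dot w\Theta(x)\dot w^{-1}$. This does not depend on the lift $\dot w$.

\begin{lem}\label{wall}
Let $x_0$ be in the interior of the wall $\alpha_i=0$ of the dominant Weyl chamber. Then $\alpha_i(x)^{\I\hbar\kappa_i}\Theta(x)$ has a limit $\Theta_i(x_0)$ as $x\to x_0$ in that Weyl chamber. For two such points, $\Theta_i(x_0')\Theta_i(x_0)^{-1}$ commutes with $\fsl_2^i$.
\end{lem}
\pf The function $\alpha_i^{\I\hbar\kappa_i}\Theta$ satisfies the equation whose coefficient is $\omega=\hbar\sum_{\beta\ne\alpha_i}\kappa_\beta\,d\beta/\beta$, conjugated by the unitary operator $\alpha_i^{\I\hbar\kappa_i}$. This coefficient is bounded near $x_0$, so the limit exists.

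Group the roots $\beta$ according to the plane that they span with $\alpha_i$. Within a group, the forms $d\beta/\beta$ agree on the wall. The sum of the $\kappa_\beta$ in the group is half the difference of the Casimir elements of two Levi subalgebras, those of the plane and of $\alpha_i$. Both contain $\fsl_2^i$. So the restriction of $\omega$ to the wall commutes with $\fsl_2^i$, and in particular with $\kappa_i$. Passing to the limit along paths parallel to the wall, we get $\I\,d\Theta_i=\omega\Theta_i$. The second claim follows.
\qed

It follows that the operators
\begin{equation}\label{Ti}
\bT_i=(J_i\Theta_i)^{-1}\cT_i\,(J_i\Theta_i),\qquad E_i=(J_i\Theta_i)^{-1}E\,(J_i\Theta_i)
\end{equation}
do not depend on $x_0$. Here $E$ is the operator of Section \ref{s31} for the $\fsl_2^i$-module $V$ and the parameter $q_i$. For each $i$, the operator $E_i$ has weight $\alpha_i$ and defines a unitary $U_{q_i}(\fsl_2)$-action on $V$, whose operator $\cT$ is $\bT_i$. We define $\bT_C$ by \eqref{TC}. The relations between different indices $i$ will be proved in Section \ref{s51}.

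\subsection{The factorization}\label{s43}
\begin{pro}\label{factor}
Assume Proposition \ref{W} for those $V_d$ which occur in the restrictions of $V$ to the subalgebras $\fsl_2^\alpha$. Put $P_V=g_r^{-1}\Theta(-b)^{-1}$. Then $\Psi_C^{-1}S_V\Psi_C=\bT_CP_V$ for every chamber $C$.
\end{pro}
\pf Take $c=\tau c_0$, with $c_0\in C$ and $\tau\to+\infty$. By Propositions \ref{canPsi} and \ref{isomono}, it suffices to show that
\begin{equation}\label{goal}
\Xi(c)^{-1}S_V(c)\Xi(c)\longrightarrow\epsilon_C\bT_C\,\epsilon_C\,P_V.
\end{equation}
Put $z_k=z_{\beta_k}$ and $\rho=\tau^{1/2}$. The points $z_1>\dots>z_r$ are at distances of order $\tau$ from one another. All the factors below are unitary, so errors in products add.

\medskip\noindent{\bf Away from the points $z_k$.} On each of the remaining intervals, \eqref{outer} has the solution
\[F^0(z)=e^{-\I\varphi(z)}\prod_\alpha|z-z_\alpha|^{-\I\hbar h_\alpha n_\alpha}\;\Theta(zb+c).\]
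Since $\Theta(sx)=s^{-\I\hbar\sum\kappa_\alpha}\Theta(x)$ for $s>0$, we have $F^0(z)=\Omega_c(z)\Theta(\pm b)+o(1)$ as $z\to\pm\infty$ with $c$ fixed. On the set $\delta\geq\rho$, the transports of \eqref{Lax} and \eqref{outer} differ by $O(1/\rho)$. Let $\Pi_k$ be the transport of \eqref{Lax} from $z_k-\rho$ to $z_k+\rho$. We obtain
\begin{equation}\label{product}
S_V(c)=Z_1\cdots Z_r\,\Theta(-b)^{-1}+o(1),\qquad Z_k=F^0(z_k+\rho)^{-1}\,\Pi_k\,F^0(z_k-\rho).
\end{equation}

\medskip\noindent{\bf Near $z_k$.} Write $\beta=\beta_k$ and $i=i_k$. On $|z-z_k|\leq\rho$, apply Lemma \ref{compare}(b) with $G_1=-\sum_{\alpha\ne\pm\beta}e_\alpha y_\alpha/\alpha(x)$. It allows us to drop all the terms of $Y$ with $\alpha\neq\pm\beta$, at the cost of an error $O(\rho/\tau)$. The gauge transformation $\exp(-\I\varphi-\I\beta(\varphi)N_\beta)$ turns the remaining equation into \eqref{rank1} for $\fsl_2^\beta$, with $\eta=\eta_\beta$ and $t=\sqrt{\beta(b)}\,(z-z_k)$.

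We have $\beta(\varphi)N_\beta=t^2N_\beta/2+Q_\beta$. Therefore, with $\Lambda_\beta=\hbar(h_\beta n_\beta+\kappa_\beta)$ and $t_0=\sqrt{\beta(b)}\,\rho$,
\[\Pi_k=e^{-\I\varphi(z_k+\rho)}e^{-\I Q_\beta}t_0^{-\I\Lambda_\beta}\;W\;t_0^{\I\Lambda_\beta}e^{\I Q_\beta}e^{\I\varphi(z_k-\rho)}+o(1).\]
On the same interval, the terms of the Casimir connection with $\alpha\ne\beta$ are $O(1/\tau)$. So, by Lemma \ref{wall} and equivariance,
\[F^0(z_k\pm\rho)=e^{-\I\varphi(z_k\pm\rho)}\,\rho^{-\I\hbar h_\beta n_\beta}\,(\beta(b)\rho)^{-\I\hbar\kappa_\beta}\,D_k\,\Theta^\pm+o(1),\]
where
\[D_k=\prod_{l\ne k}|z_k-z_l|^{-\I\hbar h_{\beta_l}n_{\beta_l}},\qquad\Theta^+=g_{k-1}\Theta_ig_{k-1}^{-1},\qquad\Theta^-=g_k\Theta_ig_k^{-1}.\]
Both copies of $\Theta_i$ are evaluated at the point ${\rm Ad}(g_{k-1}^{-1})(z_kb+c)$.

In $Z_k$, the powers of $\rho$ cancel. The powers of $\beta(b)$ leave the factor $\beta(b)^{\I\hbar(h_\beta n_\beta-\kappa_\beta)/2}$ on the right of $W$, and its inverse on the left. In terms of the standard generators $e,f,h$ of $\fsl_2^\beta$,
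\[\hbar(h_\beta n_\beta-\kappa_\beta)=\eta_\beta\Big[\big(\tfrac h2+n_\beta\big)^2-\big(\tfrac{h^2}4+\tfrac{ef+fe}2\big)-n_\beta^2\Big].\]
The first two terms commute with $W$. The third, together with the factor $\chi_\eta(N)$ in Proposition \ref{W}, gives $\Delta_\beta$ up to a constant. Hence
\[Z_k=D_k^{-1}e^{-\I Q_\beta}\Delta_\beta^{-1}\;Z_k^0\;\Delta_\beta e^{\I Q_\beta}D_k+o(1),\qquad
Z_k^0=(\Theta^+)^{-1}J_\beta^{-1}\cT_\beta\,\dot s_\beta^{-1}J_\beta\,\Theta^-.\]

\medskip\noindent{\bf The phases.} The operator $Z_k^0$ commutes with $N_\alpha$ for $\alpha\neq\beta$, and with $u+\beta(u)N_\beta$ for $u\in\tR$. In the conjugation by $D_k$, we may therefore replace $h_{\beta_l}$ by $-(\beta,\beta_l)n_\beta$. The conjugating factors are then exactly the factors of \eqref{Xi} which involve $\beta$, up to scalars. The other factors of \eqref{Xi} commute with $Z_k^0$. Thus
\[Z_k=\Xi(c)\,Z_k^0\,\Xi(c)^{-1}+o(1).\]
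Finally, ${\rm Ad}(g_{k-1})$ takes $e_{\pm\alpha_i}$ to $\epsilon_ke_{\pm\beta}$. Changing the signs of $e$ and $f$ in \eqref{rank1} conjugates $W$ by $(-1)^N$. Since $J_i$ commutes with $\dot s_i$, we get
\[\epsilon_CZ_k^0\epsilon_C=g_{k-1}\Theta_i^{-1}J_i^{-1}\cT_i^{(\beta)}\dot s_i^{-1}J_i\,\dot s_i\Theta_ig_k^{-1}=g_{k-1}\bT_i^{(\beta)}g_k^{-1}.\]
The product in \eqref{product} telescopes, and gives \eqref{goal}.
\qed

\subsection{The three-wave equation}\label{s44}
{\bf Proof of Proposition \ref{W} for all $d$.} Take $\g=\fsl_3$ and $\hbar=\eta$, with the matrix units as root vectors. We use the indices $1,2,3$ for the oscillators of the roots $\alpha_1,\alpha_1+\alpha_2,\alpha_2$, and denote the values of these roots on $b$ by $\lambda_1,\lambda_2,\lambda_3$.

There is one pair $p$; put $t=\ell_p(c)$. Modulo operators which are scalar on each weight space, $Q=-t^2N_3/2$. So \eqref{iso} becomes \eqref{3wave}. This is equation \eqref{rank1} on $\bigoplus_dV_d$, with
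\[e=a_2^*a_1,\qquad a=a_3,\qquad v_{l,m}=|N_1=m,\ N_2=l\rangle.\]

Let us compare the normalizations. We have
\[|\sigma_1-\sigma_3|=|t|\sqrt{\frac{\lambda_2}{\lambda_1\lambda_3}},\qquad
|\sigma_1-\sigma_2|=|t|\sqrt{\frac{\lambda_3}{\lambda_1\lambda_2}},\qquad
|\sigma_2-\sigma_3|=|t|\sqrt{\frac{\lambda_1}{\lambda_2\lambda_3}}.\]
Also $[ea,fa^*]=n_1n_2+n_2n_3-n_1n_3-\frac14$, while $n_1+n_2$ and $n_2+n_3$ are scalar on each weight space. Up to such a scalar, the product over pairs in \eqref{Xi} is therefore $|t|^{-\I\eta[ea,fa^*]}\prod_j\lambda_j^{-\I\eta n_j^2/2}$. These powers of $\lambda_j$ cancel those in the $\Delta_j^{-1}$.

The chamber $C_-=\{t<0\}$ has the word $s_1s_2s_1$ and $\epsilon_{C_-}=(-1)^{N_2}$. The chamber $C_+=\{t>0\}$ has the word $s_2s_1s_2$ and $\epsilon_{C_+}=1$. With $R=\Psi_{C_+}^{-1}\Psi_{C_-}$, we obtain
\begin{equation}\label{WR}
W=\chi^{-1}R\,(-1)^{N_2}\chi,\qquad\chi=\chi_\eta(N_1)\chi_\eta(N_2)\chi_\eta(N_3)=J\chi_\eta(N_3).
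\end{equation}

Now apply Proposition \ref{factor} to $V=\mathbb C^3$. This needs only the case $d\leq1$. The matrices $J_i\Theta_i$ are diagonal, and $\bT_i$ depends only on the ratio of their entries in positions $i$ and $i+1$. So one diagonal change of basis turns $\bT_1,\bT_2$ into the block matrices $\cT_1=\cT\oplus1$, $\cT_2=1\oplus\cT$. We get the local Yang-Baxter equation
\begin{equation}\label{LYB}
R\;\cT_1^{(1)}\cT_2^{(2)}\cT_1^{(3)}=\cT_2^{(3)}\cT_1^{(2)}\cT_2^{(1)}\;R.
\end{equation}
Its entries $(2,3)$ and $(3,3)$ are
\[R\,\ba_1^*\bk_2=(\bk_1\ba_2^*\ba_3+\ba_1^*\bk_3)R,\qquad R\,\ba_2^*=(-q\bk_1\ba_2^*\bk_3+\ba_1^*\ba_3^*)R.\]
Put $\sx=\bk_1\ba_2^*$ and $\sy=\ba_1^*$. Then $\sx\sy=q\sy\sx$ and $\sy^m\sx^lv_{0,0}=((q^2)_l(q^2)_m)^{1/2}v_{l,m}$. Let $P_{12}$ exchange the first two oscillators. The two relations become
\[(RP_{12})\,\sx=(\sx\ba_3+\sy\bk_3)(RP_{12}),\qquad(RP_{12})\,\sy=(-q\sx\bk_3+\sy\ba_3^*)(RP_{12}).\]
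By \eqref{WR} and the case $d=0$, the operator $RP_{12}$ is the identity where $N_1=N_2=0$. Comparison with \eqref{plane} gives $RP_{12}=\cT$. Since $P_{12}(-1)^{N_2}=\dot s^{-1}$, formula \eqref{WR} is the required identity.
\qed

Proposition \ref{factor} now holds for all $\g$ and all $V$.

\section{Stokes matrices, intertwiners and the bar involution}
In Section \ref{s51}, we derive the relations of $U_q(\g)$ from isomonodromy and prove Theorems \ref{soib} and \ref{main}. Section \ref{s52} treats the tetrahedron equation and the WKB limit. Section \ref{s53} proves Theorem \ref{bar}.

\subsection{The quantum group relations}\label{s51}
{\bf The proof of Theorem \ref{soib}.} It remains to show that the operators $E_i$ of \eqref{Ti} define a $U_q(\g)$-module. Relation \eqref{Uq} holds for $i=j$ by construction. Let $i\ne j$.

The weight spaces of $\cF$ of weights $0,\alpha_i,\alpha_j$ are lines, spanned by $|0\rangle$, $|\alpha_i\rangle=a_{\alpha_i}^*|0\rangle$ and $|\alpha_j\rangle$. By Lemma \ref{entries}, the operator $O=\langle0|\bT_C|0\rangle$ on $V$ is invertible. Put
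\[A_i=\langle0|\bT_C|\alpha_i\rangle O^{-1},\qquad B_j=\langle\alpha_j|\bT_C|0\rangle O^{-1},\qquad M_{ji}=\langle\alpha_j|\bT_C|\alpha_i\rangle O^{-1}.\]
By Proposition \ref{factor}, a change of chamber conjugates $\bT_C$ by a weight preserving unitary operator on $\cF$. So it multiplies $A_i$ and $B_j$ by phases, and $M_{ji}$ by the product of these phases. Hence each of the identities
\[M_{ji}=A_iB_j,\qquad M_{ji}=B_jA_i\]
holds in all chambers as soon as it holds in one.

The factors of \eqref{TC} act on different oscillators. A matrix element of $\bT_C$ is therefore the ordered product of matrix elements of the factors. This gives the first identity when $\alpha_i$ precedes $\alpha_j$, and the second when $\alpha_j$ precedes $\alpha_i$. One case occurs for $C$ and the other for $-C$. We conclude that $A_iB_j=B_jA_i$.

Choose a chamber in which $\sigma_{\alpha_i}$ is the smallest among the simple roots. Then $\beta_1=\alpha_i$, and Lemma \ref{entries} shows that $A_i$ is a nonzero multiple of $E_iK_i^{-1/2}$. In the same way, $B_j$ is a nonzero multiple of $E_j^*K_j^{1/2}$. Now
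\[[E_iK_i^{-1/2},E_j^*K_j^{1/2}]=q^{(\alpha_i,\alpha_j)/2}\,[E_i,E_j^*]\,K_i^{-1/2}K_j^{1/2}.\]
So $[E_i,E_j^*]=0$.

The Serre relations follow by a standard argument. Relations \eqref{Uq} imply that each Serre expression in the $E_i$ commutes with all the $E_k^*$ (see \cite[Chapter 4]{Ja}). It also kills $V^+=\bigcap\ker E_k$. Since $V=V^++\sum_kE_k^*V$, descending induction on the weight shows that it vanishes on $V$.
\qed

\noindent{\bf The proof of Theorem \ref{main}.} The $U_q(\g)$-module just constructed has the character of $V$, so every irreducible module occurs. By Theorem \ref{soib}, the unitary operator $\Psi_{C'}^{-1}\Psi_C$ intertwines $\bT_C$ and $\bT_{C'}$ for all modules. It fixes $|0\rangle$, because $H_u|0\rangle=0$ and $\Xi|0\rangle=|0\rangle$. Theorem \ref{Soibelman} gives
\begin{equation}\label{StokesR}
\Psi_{C'}^{-1}\Psi_C=R_{C'C}.
\end{equation}
Define $\mathcal I$ by the required formula in one chamber. By \eqref{StokesR} and Theorem \ref{KOY}, the formula holds in all chambers.
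\qed

\begin{rmk}
For a given $b$, some reduced words may not come from a chamber. In rank two, both words do. Any two reduced words are related by braid moves, so every PBW transition matrix is a product of Stokes matrices of rank two.
\end{rmk}

\subsection{The tetrahedron equation and the WKB limit}\label{s52}
{\bf The proof of Corollary \ref{tetra}.} By \eqref{StokesR}, the operator $R$ in \eqref{WR} is the intertwiner for $\fsl_3$. This is the Kapranov-Voevodsky operator, written in the orthonormal basis.

For $\fsl_n$, write $ij$, with $i<j$, for the positive roots. At a generic point of the hyperplane $\sigma_{ij}=\sigma_{jk}$, the only coincidence is $\sigma_{ij}=\sigma_{ik}=\sigma_{jk}$. Crossing it from $\sigma_{ij}<\sigma_{jk}$ to $\sigma_{ij}>\sigma_{jk}$ reverses these three consecutive roots, and changes the reduced word by one braid move. By the uniqueness in Theorem \ref{Soibelman}, the Stokes matrix is $R_{ij,ik,jk}$. The other walls only exchange commuting reflections, and their Stokes matrices are trivial.

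Let $n=4$. The difference $\sigma_{ij}-\sigma_{jk}$ is a positive multiple of the second divided difference of the points $(b_i,c_i)$, $(b_j,c_j)$, $(b_k,c_k)$. By cubic interpolation, that divided difference is $\xi+\xi'(b_i+b_j+b_k)$, where $\xi,\xi'$ are coordinates on the plane $\tR/\mathbb Rb$. Start from a chamber where all four are negative. One half turn crosses the four lines in the order $123,124,134,234$, and the other half turn crosses them in the reverse order. Numbering the roots $12,13,23,14,24,34$ from $1$ to $6$, we obtain the two sides of \eqref{TE}.
\qed

In the same way, the Stokes matrix of type $C_2$ is the intertwiner which solves the three dimensional reflection equation in \cite{KO}.

The PBW transition matrices are regular at $q=0$. Their values there are the permutation matrices of Lusztig's piecewise linear bijections between the parametrizations of the canonical basis \cite{Lu1,Sa}. Hence Theorem \ref{main} also determines the WKB limit.

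\begin{cor}
As $\hbar\to+\infty$, the Stokes matrix $\Psi_{C'}^{-1}\Psi_C$ tends to the permutation matrix of Lusztig's bijection for the reduced words of $C$ and $C'$.
\end{cor}

\subsection{The bar involution}\label{s53}
Fix $c\in C$. Define the {\em energy} of $m$ to be $\mathcal E(m)=\sum m_\alpha\alpha(b)\sigma_\alpha(c)^2$, the eigenvalue of $-2Q(c)$ on $|m\rangle$. We restrict \eqref{iso} to the complex line $\{tc\}$, and continue $\Xi(tc)$ analytically from $t>0$ to the upper half plane.

By \eqref{line} in the Appendix, there is a formal solution $(1+O(1/t))\,\Xi(tc)\epsilon_C$. Its exponential factors are $e^{\I t^2\mathcal E(m)/2}$. For $j=0,1,2$, there is a unique solution $\Psi_j$ with this asymptotic expansion in the sector $|\arg t-j\pi/2|<\pi/2$ (see e.g. \cite{Ba}). We have $\Psi_0=\Psi_C$, and $\Psi_2$ is $\Psi_{-C}$ times a diagonal operator. We define $\Psi_c^{\rm im}=\Psi_1$, extended to a solution of \eqref{iso}.

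Comparing the asymptotics in the first and second quadrants gives the usual triangularity:
\begin{equation}\label{triangular}
\Psi_1^{-1}\Psi_0-1\ \text{ strictly raises the energy},\qquad\Psi_2^{-1}\Psi_1-1\ \text{ strictly lowers it}.
\end{equation}

On $U_q^+(\g)$ over $\mathbb Q(q)$, let $x\mapsto\bar x$ be the ring involution which fixes the $E_i$ and inverts $q$. Let $x\mapsto x^{\rm op}$ be the linear anti-automorphism which fixes the $E_i$. We use the following known facts. Formulas are specialized at $q=e^{-\pi\hbar}$ only after the bar has been applied.
\begin{itemize}
\item[(i)] The root vectors of $-C$ are the $E_\beta^{\rm op}$, and $\overline{E_\beta}$ is $E_\beta^{\rm op}$ times a signed power of $q$. This follows from the symmetries of the $T_i$ in \cite[37.2.4]{Lu2}.
\item[(ii)] There is a nondegenerate symmetric form for which the PBW bases are orthogonal. For homogeneous $x,y$, the value $\overline{(\bar x,\bar y)}$ is a nonzero multiple of $(x,y^{\rm op})$ \cite[1.2 and 38.2]{Lu2}.
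\item[(iii)] For $k<l$, the product $E_{\beta_l}E_{\beta_k}$ is a power of $q$ times $E_{\beta_k}E_{\beta_l}$, plus a combination of monomials in $E_{\beta_{k+1}},\dots,E_{\beta_{l-1}}$ \cite{LS}.
\item[(iv)] The matrix of the bar involution in a PBW basis has entries in $\mathbb Z[q,q^{-1}]$, and its diagonal entries are $1$ \cite{Lu1,BKM}.
\end{itemize}

\noindent{\bf The proof of Theorem \ref{bar}.} Let $\Psi'$ be the fundamental solution with $\Psi'|m\rangle=\mathcal I\big(\varrho(m)\overline{E_C(m)}\big)$. We must show that $\Psi'=\Psi_1$.

The energy of $m$ is the second moment of the measure which puts mass $m_\alpha\alpha(b)$ at $\sigma_\alpha(c)$. The total mass and the mean of this measure depend only on the weight. The extra monomials in (iii) have measures supported strictly between $\sigma_{\beta_k}(c)$ and $\sigma_{\beta_l}(c)$. By convexity, they have smaller energy than $E_{\beta_k}E_{\beta_l}$.

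By (i), $\overline{E_C(m)}$ is a multiple of a product of root vectors of $-C$, taken in the reverse order. Straightening this product by (iii), we get
\begin{equation}\label{lower}
\overline{E_C(m)}\in\mathbb Q(q)E_{-C}(m)+\sum_{\mathcal E(m')<\mathcal E(m)}\mathbb Q(q)E_{-C}(m').
\end{equation}
So $\Psi_2^{-1}\Psi'$ is a diagonal operator plus one which strictly lowers the energy.

Next, suppose that $E_C(m')$ occurs in $\overline{E_C(m)}$. By (ii), $E_C(m)$ then occurs in $\overline{E_C(m')}^{\,\rm op}$. Since $E_{-C}(m)^{\rm op}=E_C(m)$, formula \eqref{lower} forces $m=m'$ or $\mathcal E(m)<\mathcal E(m')$. With (iv), this shows that $\Psi_0^{-1}\Psi'-1$ strictly raises the energy.

By \eqref{triangular}, the operator $\Psi_1^{-1}\Psi'$ is thus the identity plus a raising operator, and also a diagonal operator plus a lowering one. Hence it is the identity.
\qed

\appendix
\section{Appendix: Proof of Proposition \ref{canPsi}}
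Equation \eqref{iso} reads $\I\,d\Psi=(dQ+B)\Psi$, with $B=\sqrt\hbar\sum_p(X_p+X_p^*)\,d\ell_p$. For $p=\{\alpha,\beta\}$ and $\gamma=\alpha+\beta$, we have $\alpha(b)\sigma_\alpha^2+\beta(b)\sigma_\beta^2-\gamma(b)\sigma_\gamma^2=\ell_p^2$. Therefore
\[[Q,X_p]=\tfrac12\ell_p^2X_p.\]
We shall apply Lemma \ref{compare}(a) with
\[D=dQ,\qquad G_1=\sqrt\hbar\sum_p\frac{X_p^*-X_p}{\ell_p},\qquad\delta=\min_{\alpha\ne\beta}|\sigma_\alpha-\sigma_\beta|.\]
Then $[D,G_1]=-B$. Write $A=\frac12[B,G_1]=\sum_kA_k$, where $A_k$ shifts the occupation numbers by $k\in\mathbb Z^{\sfPhi_+}$. We have $[Q,A_k]=Q^kA_k$, for the quadratic form $Q^k=-\frac12\sum k_\alpha\alpha(b)\sigma_\alpha^2$.

\medskip\noindent{\bf The diagonal part.} The operators $X_p,X_p^*$ have pairwise distinct shifts, so $A_0=\hbar\sum_p[X_p,X_p^*]\,d\ell_p/\ell_p$. Put $n_{\alpha\beta}=n_\alpha n_\beta-\frac14$. Then
\[[X_p,X_p^*]=\nu_{\alpha\beta}^2(n_{\alpha\gamma}+n_{\beta\gamma}-n_{\alpha\beta}),\]
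and the three differences of $\sigma_\alpha,\sigma_\beta,\sigma_\gamma$ are all proportional to $\ell_p$. Applying $[e_\alpha,e_{-\alpha}]=h_\alpha$ to $e_\beta$ gives $\nu_{-\alpha,\beta}^2-\nu_{\alpha\beta}^2=(\alpha,\beta)$, where $\nu$ is zero when the sum of its indices is not a root. Collecting terms, we find
\[A_0=\hbar\sum_{\{\alpha,\beta\}}(\alpha,\beta)\,n_{\alpha\beta}\,d\log|\sigma_\alpha-\sigma_\beta|.\]
Thus $\I\,d\Xi=(dQ+A_0)\Xi$.

\medskip\noindent{\bf The off-diagonal part.} We first exclude resonances.

\begin{lem}\label{nonres}
If $k\ne0$ and $A_k\ne0$, then $|dQ^k|$ is bounded below by a positive multiple of $\delta$.
\end{lem}
\pf The shift $k$ comes from a nonzero commutator involving two pairs $p\ne p'$, so $Q^k=\pm\frac12\ell_p^2\pm\frac12\ell_{p'}^2$. The claim is clear unless the signs are opposite and $\ell_p^2=\ell_{p'}^2$. In that case $[X_p,X_{p'}^*]\ne0$, so the two pairs have a common member or the same sum. This common root is positive on $b$, whereas $\ell_p(b)=0$. Hence the root and $\ell_p$ span a plane, which contains both pairs. The roots in this plane form a system of type $B_2$ or $G_2$.

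Let $\alpha,\beta$ be its long and short simple roots, and put $s=\alpha(b)$, $t=\beta(b)$. For $p=\{\mu,\mu'\}$, the function $\ell_p^{-2}$ equals $\mu(b)\mu'(b)(\mu+\mu')(b)/\det(\mu,\mu')^2$, up to a factor independent of $p$. The values are as follows; only the first two occur in type $B_2$.
\[\begin{array}{l|l}
\{\alpha,\beta\}&v_1=st(s+t)\\
\{\alpha+\beta,\beta\}&v_2=t(s+t)(s+2t)\\
\{\alpha+2\beta,\beta\}&v_3=t(s+2t)(s+3t)\\
\{\alpha+\beta,\alpha+2\beta\}&v_4=(s+t)(s+2t)(2s+3t)\\
\{\alpha,\alpha+3\beta\}&v_5=s(s+3t)(2s+3t)/9
\end{array}\]
We have $v_1<v_2<v_3<v_4$ and $v_1<v_5<v_4$. The fifth pair shares neither a member nor its sum with the second or the third. So the exceptional case does not occur.
\qed

Next, the Jacobi identity and $[dQ,G_1]=-B$ give
\[[\partial_uQ,A(v)]-[\partial_vQ,A(u)]=\tfrac12\big[[\partial_uQ,B(v)]-[\partial_vQ,B(u)],G_1\big]+[B(u),B(v)].\]
Both terms on the right vanish, as one sees from the linear and constant parts in $c$ of $[H_u(c),H_v(c)]=0$. Hence $dQ^k\wedge A_k=0$ for every $k$. Using the Euclidean product of one-forms, we define
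\[G_2=-\sum_{k\ne0,\ A_k\neq0}\frac{\langle A_k,dQ^k\rangle}{|dQ^k|^2}.\]
Then $A+[dQ,G_2]=A_0$. The function $G_2$ is anti-Hermitian, since $A_k^*=A_{-k}$ and $Q^{-k}=-Q^k$. By Lemma \ref{nonres}, $G_2=O(\delta^{-2})$ and $dG_2=O(\delta^{-3})$. So Lemma \ref{compare}(a) applies.

\medskip\noindent{\bf Conclusion.} Let $\Psi$ be a unitary solution and $c\in C$. On the ray $\tau c$, the function $\delta$ grows linearly. By Lemma \ref{compare}(a), $\Xi(\tau c)^{-1}\Psi(\tau c)$ has a unitary limit as $\tau\to+\infty$. Let $c'$ be another point of the convex cone $C$. On the segment from $\tau c$ to $\tau c'$, both $\delta$ and the length are of order $\tau$, so the error in the lemma is $O(1/\tau)$. The limit is therefore the same for $c$ and $c'$. Multiplying $\Psi$ on the right by a constant, we make it equal to $\epsilon_C$, and this determines the constant. This proves Proposition \ref{canPsi}.
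\qed

We finally record the form used in Section \ref{s53}. The functions $G_1,G_2$ are homogeneous of degrees $-1,-2$. So the expansion in the proof of Lemma \ref{compare} is also valid on the complex line $\{tc\}$. There $\exp(G_1(c)/t+G_2(c)/t^2)$ transforms \eqref{iso} into
\begin{equation}\label{line}
\I\frac{d\Psi}{dt}=\Big(2tQ(c)+\frac\hbar t\sum_{\{\alpha,\beta\}}(\alpha,\beta)n_{\alpha\beta}+O(t^{-2})\Big)\Psi,
\end{equation}
with a remainder holomorphic at infinity. The formal exponents are purely imaginary, so no two of them differ by a nonzero integer. Hence there is a unique formal solution $(1+O(1/t))\,\Xi(tc)\epsilon_C$, even when $Q(c)$ has multiple eigenvalues.

\end{document}
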